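\documentclass[11pt,reqno]{amsart}
\usepackage[left=2.9cm,right=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\epsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\begin{document}
\title{Rigidity of stable tangent maps to spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the non-constant stable tangent maps to the round $k$-sphere in the lowest dimension where they exist, for $k=4,5$ and for $k\ge200$. They are radial projections onto totally geodesic spheres. This identifies the top stratum of the singular set of a stable stationary harmonic map, and for $k=4,5$ shows that it is a H\"older manifold. We also prove that a non-constant harmonic map from $\Sp^n$ to $\Sp^k$, $3\le n\le k$, has index at least $k+1$, with equality only for totally geodesic isometric embeddings.
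\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
A map $u$ into the unit sphere $\Sp^k\subset\R^{k+1}$ is \textbf{harmonic} if $-\Delta u=|\nabla u|^2u$. Let $k\ge3$ and $n=\min\{k,6\}$. X. Li \cite{Li} proved that a stable stationary harmonic map from a Riemannian $d$-manifold to $\Sp^k$ satisfies
\begin{equation}\label{eq:Li}
\dim_{\Hau}\sing u\le d-n-1 .
\end{equation}
Equality holds for the \textbf{model maps}
$$\R^{n+1}\times\R^{d-n-1}\ni(x',x'')\longmapsto Qx'/|x'|,$$
where the splitting of $\R^d$ is orthogonal and $Q:\R^{n+1}\to\R^{k+1}$ is a linear isometric embedding. These maps minimize energy \cite{JK,Lin,SU}.

The exponent in \eqref{eq:Li} therefore cannot be lowered. We show that it can be lowered once the singularities of model type are set aside.

\begin{thm}\label{thm:1}
Let $\Omega$ be a Riemannian $d$-manifold, $u:\Omega\to\Sp^k$ a stable stationary harmonic map, and $n=\min\{k,6\}$. Assume one of the following:
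\begin{enumerate}
\item[(a)] $3\le k\le5$;
\item[(b)] $k\ge200$;
\item[(c)] $k\ge7$ and $u$ takes values in a closed hemisphere.
\end{enumerate}
Let $\Sigma$ be the set of points at which some tangent map of $u$ is a model map.
\begin{enumerate}
\item We have $\dim_{\Hau}(\sing u\setminus\Sigma)\le d-n-2$.
\item If $d=n+1$, every tangent map at a singular point is a model map. In case (a), every singularity then has degree $\pm1$.
\item In case (a), if $\Omega$ is an open subset of $\R^d$, then $\Sigma$ is relatively open in $\sing u$ and is an embedded $C^{0,\alpha}$ manifold of dimension $d-k-1$ for every $\alpha<1$.
\end{enumerate}
\end{thm}

The theorem follows from a classification in the critical dimension. A $0$-homogeneous map is called \textbf{regular} if it is smooth away from the origin.

\begin{thm}\label{thm:2}
Let $n=\min\{k,6\}$ and let $u:\R^{n+1}\to\Sp^k$ be a non-constant regular $0$-homogeneous stable harmonic map. If (a), (b) or (c) holds, then $u(x)=Qx/|x|$ for a linear isometric embedding $Q$.
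\end{thm}

In particular, up to orthogonal transformations, $x/|x|$ is the only non-constant minimizing tangent map $\R^5\to\Sp^4$ or $\R^6\to\Sp^5$. We expect Theorem \ref{thm:2} to hold for every $k\ge3$. We do not prove this: the case $\R^7\to\Sp^k$ with $6\le k\le199$ remains open, except under (c). The number $200$ has not been optimized.

Our last result is the optimal index estimate when $k\ge n$.

\begin{thm}\label{thm:3}
Let $3\le n\le k$. Every non-constant smooth harmonic map $u:\Sp^n\to\Sp^k$ has index at least $k+1$. Equality holds if and only if $u$ is the restriction of a linear isometric embedding.
\end{thm}

\subsection{History and related results}
R. Schoen and K. Uhlenbeck \cite{SU} initiated the use of stability to exclude singularities of sphere-valued maps. F. Lin and C. Wang \cite{LW} improved their dimension bounds, and X. Li \cite{Li} obtained the optimal bound \eqref{eq:Li}.

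Much less is known about the singularities that do occur. H. Brezis, J. Coron and E. Lieb \cite{BCL} classified the minimizing tangent maps $\R^3\to\Sp^2$. T. Nakajima \cite{N1} classified the stable tangent maps $\R^4\to\Sp^3$, which is the case $k=3$ of Theorem \ref{thm:2}. M. Gianocca, A. Guerra and D. Ziener \cite{GGZ} list these as the only classifications preceding their own, which concern complex projective targets. For $k=4,5,6$, X. Li \cite{Li2} proved that the tangent maps in dimension $k+1$ are radial projections when the boundary data are generic. Theorem \ref{thm:1}(2) removes this assumption for $k=4,5$. Part (3) extends the H\"older structure theorems of R. Hardt and F. Lin \cite{HL} for $B^4\to\Sp^2$ and of F. Lin and C. Wang \cite{LW} for $B^5\to\Sp^3$. It is deduced from the classification by the same kind of Reifenberg argument.

Y. L. Xin \cite{Xin} and A. El Soufi \cite{ES} proved the index bound $n+1$ for non-constant harmonic maps from $\Sp^n$, $n\ge3$. T. Nakajima \cite{N2} characterized equality when $k=n$, and X. Li \cite{Li} obtained the bound $n+2$ when $k>n$. In Theorem \ref{thm:3}, the bound is new for $k\ge n+2$ and the equality case is new for $k>n$.

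\subsection{Sketch of the proofs}
We restrict the map to $\Sp^n$, write $u=\bar u+Ax+w$ with $w$ of degree at least two, and aim to show $w=0$. Three ingredients come from \cite{Li}: the matrix $A$, the conformal fields $Y_j$ of the target corrected by rotations, and their coupling with the conformal fields $X_j$ of the domain. The difficulty is that a non-constant stable map now exists, so the estimates must be equalities for it.

For $n=k\le5$ we test stability with $Y_j-q_jX_j$, which vanishes for the identity map. Summing over $j$ gives a negative multiple of the energy excess, plus an error caused by the anisotropy of $u$. The individual inequalities bound this error, which settles $n=4$. For $n=5$ we add a multiple of a quadratic polynomial to the weight of the conformal fields. The stress-energy identity lets us choose the polynomial so that it cancels the error at a smaller cost.

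For $n=6$ the directions normal to $\operatorname{Im}A$ give an almost nonnegative scalar quadratic form. We test it with $\alpha+1-\langle u,Bx\rangle$ for a suitable matrix $B$. The harmonic map equation turns the result into a quadratic expression in $u$, which we estimate using vector spherical harmonics.

\subsection{Organization of the paper}
Section \ref{s:pre} collects the identities we need. Theorem \ref{thm:2} is proved in Section \ref{s:low} for $n\le5$ and in Section \ref{s:six} for $n=6$. Sections \ref{s:sing} and \ref{s:index} contain the proofs of Theorems \ref{thm:1} and \ref{thm:3}.

\section{Preliminaries}\label{s:pre}
\subsection{Stable stationary harmonic maps to spheres}
A weakly harmonic map is \textbf{stationary} if it is also critical for compactly supported variations of the domain. It is \textbf{stable} if the form
$$I(X,Y)=\int\langle\nabla X,\nabla Y\rangle-|\nabla u|^2\langle X,Y\rangle$$
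is nonnegative on bounded, compactly supported $W^{1,2}$ fields with $\langle X,u\rangle=0$.

We use the following compactness theorem \cite{HW,LW}. For $k\ge3$, a sequence of stable stationary harmonic maps to $\Sp^k$ with locally bounded energy subconverges strongly in $W^{1,2}_{\rm loc}$ to a stable stationary harmonic map. The same holds for blow-up sequences on a Riemannian domain. By $\eps$-regularity \cite{Ev}, the convergence is smooth away from the singular set of the limit.

Except in Section \ref{s:sing}, from now on $u:\Sp^n\to\Sp^k$ is a non-constant smooth harmonic map with $3\le n\le k$. Integrals are taken with respect to the uniform probability measure, and $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ product and norm. For a symmetric bilinear form we abbreviate $I(X,X)$ to $I(X)$. Put
$$f=|\nabla u|^2,\qquad E=\int f,\qquad \mu=\frac{(n-1)^2}4,\qquad \tau=\mu-(n-2)=\frac{(n-3)^2}4 .$$
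If the $0$-homogeneous extension of $u$ is stable, then by \cite{SU}
\begin{equation}\label{eq:H}
H(X):=I(X)+\mu\|X\|^2\ge0\qquad\text{whenever }\langle X,u\rangle=0 .
\end{equation}

\subsection{Spherical harmonic components}
Let $\phi_l$ denote the component of degree $l$ of a function $\phi$. Its eigenvalue is $\lambda_l=l(l+n-1)$. For spherical harmonics $\phi,\psi,\chi$ with eigenvalues $\lambda,\lambda',\lambda''$, integration by parts gives
\begin{equation}\label{eq:triple}
\int\phi\,\nabla\psi\cdot\nabla\chi=\tfrac12(\lambda'+\lambda''-\lambda)\int\phi\psi\chi .
\end{equation}
If $\varphi=\sum_j c_j(x_j^2-\frac1{n+1})$ and $\bar c$ is the average of the $c_j$, then
\begin{equation}\label{eq:quad}
\int\varphi x_j^2=\frac{2(c_j-\bar c)}{(n+1)(n+3)},\qquad \|\varphi\|^2=\frac{2\sum_j(c_j-\bar c)^2}{(n+1)(n+3)} .
\end{equation}

Write $u=\bar u+Ax+w$ with $w=\sum_{l\ge2}u_l$. By the singular value decomposition we choose coordinates in which $\R^{n+1}\subset\R^{k+1}$ and $Ae_j=a_je_j$ with $a_j\ge0$. We set $a_j=0$ for $j>n+1$. Define
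$$m_l=\|u_l\|^2,\qquad M=1-m_0>0,\qquad r=\|w\|^2,\qquad \eps=E-nM=\sum_{l\ge2}(\lambda_l-n)m_l .$$
For the coordinates $w^j$ of $w$, let $r_j=\|w^j\|^2$ and $\eps_j=\|\nabla w^j\|^2-nr_j$. Then
$$\sum_j\eps_j=\eps,\qquad 0\le(n+2)r_j\le\eps_j,\qquad \sum_ja_j^2=(n+1)(M-r).$$

\begin{lem}\label{lem:zero}
If $\eps=0$, then $u$ is the restriction of a linear isometric embedding.
\end{lem}
\begin{proof}
We have $u=\bar u+Ax$ with $A\ne0$, so the equation reads $nAx=fu$. At a point where $Ax\ne0$, it gives $u(\pm x)=\pm Ax/|Ax|$. Hence $\bar u=0$ and $|Ax|\equiv1$.
\end{proof}

\subsection{Jacobi operator and test fields}
For a unit vector $\theta\in\R^{n+1}$, let $t=\langle\theta,x\rangle$ and $X_\theta=du(\nabla t)$. By \cite{Xin,ES}, the fields $X_\theta$ span an $(n+1)$-dimensional space and
\begin{equation}\label{eq:X}
I(X_\theta,\cdot)=-(n-2)(X_\theta,\cdot),\qquad H(X_\theta,\cdot)=\tau(X_\theta,\cdot).
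\end{equation}
The stress-energy tensor $\langle du,du\rangle-\frac12fg$ is divergence free. Testing it with $\nabla t$ and with $t\nabla t$, and using $\nabla^2t=-tg$, we obtain
\begin{equation}\label{eq:stress}
\int ft=0,\qquad 2\|X_\theta\|^2=E-(n-1)\int ft^2 .
\end{equation}
We write $X_j=X_{e_j}$ and $\Gamma_j=\|X_j\|^2$, so that $\sum_j\Gamma_j=E$.

For $b\in\R^{k+1}$, let $u^b=\langle u,b\rangle$ and $\hat b=b-u^bu$. If $|b|=1$, then $\langle-\Delta\hat b,\hat b\rangle=2|\nabla u^b|^2$. Hence, for every smooth function $\phi$,
\begin{equation}\label{eq:phi}
\begin{aligned}
I(\hat b,\phi\hat b)&=\int\phi\,\big(2|\nabla u^b|^2-f(1-(u^b)^2)\big),\\
I(\phi\hat b)&=\int(|\nabla\phi|^2-f\phi^2)(1-(u^b)^2)+2\phi^2|\nabla u^b|^2 .
\end{aligned}
\end{equation}
Following \cite{Li}, we set
$$Y_b=\hat b-K_b,\qquad K_b=\langle\bar u,u\rangle b-u^b\bar u,\qquad Y_j=Y_{e_j}.$$
The field $K_b$ is an infinitesimal rotation of the target, so $I(K_b,\cdot)=0$. By \eqref{eq:X} it is orthogonal to every $X_\theta$.

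For $|b|=1$, let $T_b=\|\nabla u^b\|^2=\int f(u^b)^2$ and $C_b=\|u^b-\bar u^b\|^2$, so that $T_b\ge nC_b$. We have $(\hat b,K_b)=m_0-(\bar u^b)^2$ and $|K_b|^2\le m_0-(\bar u^b)^2$. Together with \eqref{eq:phi}, this gives
\begin{equation}\label{eq:Y}
I(Y_b)=3T_b-E,\qquad \|Y_b\|^2\le M-C_b,\qquad (X_j,Y_j)=\frac n{n+1}a_j .
\end{equation}
Since $C_{e_j}=\frac{a_j^2}{n+1}+r_j$ and $T_{e_j}=nC_{e_j}+\eps_j$, we obtain the following.

\begin{prop}
For $1\le j\le n+1$ and $q\in\R$,
\begin{equation}\label{eq:CS}
\frac{n^2a_j^2}{(n+1)^2}\le\Gamma_j\Big(M-\frac{a_j^2}{n+1}\Big)
\end{equation}
and
\begin{equation}\label{eq:dir}
H(Y_j-qX_j)\le\frac{3n-\mu}{n+1}a_j^2+3\eps_j+(3n-\mu)r_j+(\mu-n)M-\eps-\tau\Big(\frac{2nqa_j}{n+1}-q^2\Gamma_j\Big).
\end{equation}
With $q=0$, inequality \eqref{eq:dir} also holds for $j>n+1$.
\end{prop}

\section{Rigidity of stable tangent maps, when $n=k\le5$}\label{s:low}
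\begin{thm}\label{thm:low}
If $3\le n=k\le5$ and \eqref{eq:H} holds, then $\eps=0$.
\end{thm}

A hat over $\eps$, $r$ or $m_l$ will denote division by $M$. Define
$$s_j=\frac{a_j^2}M,\qquad\gamma_j=\frac{(n+1)\Gamma_j}{nM},\qquad\bar\gamma=1+\frac{\hat\eps}n,\qquad\eta_j=\gamma_j-\bar\gamma,\qquad J=\{j:\eta_j<0\}.$$
Then $\sum\eta_j=0$ and $\sum s_j=(n+1)(1-\hat r)$. Put
$$y_j=\frac{s_j}{\max\{\gamma_j,\bar\gamma\}},\qquad q_j=\frac{a_j}{\max\{\gamma_j,\bar\gamma\}} .$$
By \eqref{eq:CS} and $M\le1$, we have $s_j\le(n+1)\gamma_j/(n+\gamma_j)\le\max\{1,\gamma_j\}$. Therefore
$$0\le y_j\le1,\qquad 0\le q_j\le1,\qquad q_ja_j=My_j .$$
Fix a unit vector $b$ with $\bar u=\sqrt{m_0}\,b$.

\begin{lem}
We have
\begin{equation}\label{eq:sum}
\begin{aligned}
\frac1M\sum_jH(Y_j-q_jX_j)\le{}&-(n-2-\tau)\hat\eps+n\tau\hat r+\frac{n\tau}{(n+1)\bar\gamma}\sum_{j\in J}(1-y_j)|\eta_j|\\
&-\mu(n-1)m_0\Big(1-\frac{C_b}M\Big)
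\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:defect}
(n-\mu)\sum_{j\in J}(1-y_j)\le\sum_{l\ge2}(3\lambda_l-\mu)\hat m_l-\Big(1-\frac{3n-\mu}{n(n+1)}\Big)\hat\eps .
\end{equation}
\end{lem}
\begin{proof}
Checking the two signs of $\eta_j$ separately and using $M\le1$, we find
\begin{equation}\label{eq:gain}
\frac{2nq_ja_j}{n+1}-q_j^2\Gamma_j\ge\frac{nM}{n+1}\Big(2y_j-\frac{y_j\gamma_j}{\max\{\gamma_j,\bar\gamma\}}\Big)=\frac{nM}{n+1}\cdot\frac{s_j-y_j\eta_j}{\bar\gamma}.
\end{equation}
We also have $\sum_j\langle\hat e_j,K_{e_j}\rangle=n\langle\bar u,u\rangle$ and $\sum_j|K_{e_j}|^2=(n-1)\langle\bar u,u\rangle^2+m_0$. It follows that
\begin{equation}\label{eq:sumY}
\sum_jH(Y_j)=n\tau M-(n-2)\eps-\mu(n-1)m_0(M-C_b).
\end{equation}
Inequality \eqref{eq:sum} follows from \eqref{eq:gain} and \eqref{eq:sumY}, because
$$n-\frac{n(1-\hat r)}{\bar\gamma}\le\hat\eps+n\hat r,\qquad \sum_jy_j\eta_j=\sum_j(y_j-1)\eta_j\le\sum_{j\in J}(1-y_j)|\eta_j| .$$

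For $j\in J$, the right side of \eqref{eq:gain} is at least $nMy_j/(n+1)$, and $s_j\le y_j+\hat\eps/n$. Note that $3n-\mu-n\tau=(n+1)(n-\mu)$. So \eqref{eq:H} and \eqref{eq:dir} give
$$(n-\mu)(1-y_j)\le\frac{3\eps_j+(3n-\mu)r_j}M-\Big(1-\frac{3n-\mu}{n(n+1)}\Big)\hat\eps .$$
The last bracket lies in $(0,1)$. Summing over $J$ proves \eqref{eq:defect} if $J\ne\emptyset$. If $J=\emptyset$, it holds because its right side is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
If $n=3$, then $\tau=0$ and \eqref{eq:sum} gives $\eps=0$.

If $n=4$, then $\mu=\frac94$, $\tau=\frac14$ and $\hat r\le\hat\eps/6$. Inequality \eqref{eq:defect} gives $\frac74\sum_J(1-y_j)\le\frac{37}8\hat\eps$, so $\sum_J(1-y_j)\le3\hat\eps$. Since $|\eta_j|\le\bar\gamma$ on $J$, \eqref{eq:sum} yields $0\le(-\frac74+\frac16+\frac35)\hat\eps$. Thus $\eps=0$.

Let $n=5$, so that $\mu=4$, $\tau=1$, $\lambda_2=12$ and $\lambda_3=21$. Now \eqref{eq:defect} reads
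\begin{equation}\label{eq:Xi}
\sum_{j\in J}(1-y_j)\le\sum_{l\ge2}\frac{71\lambda_l-25}{30}\,\hat m_l\le4\hat\eps .
\end{equation}
Sum the inequalities $H(Y_{b'})\ge0$ over an orthonormal basis of $b^\perp$. By \eqref{eq:Y},
$$0\le-2E-3T_b+16M+4C_b\le6M-11C_b .$$
Hence the last term of \eqref{eq:sum} is at most $-7m_0$. In the same way \eqref{eq:sumY} gives $3\hat\eps\le5-7m_0$, and so
\begin{equation}\label{eq:apriori}
\hat\eps\le\tfrac53M .
\end{equation}

Set $c_j=(1-y_j)/(3\bar\gamma)$ for $j\in J$ and $c_j=0$ otherwise. Let $\varphi=\sum_jc_j(x_j^2-\frac16)$ and $S=\sum_J(1-y_j)^2$. Since $c_j\ge0$, we have $\sum(c_j-\bar c)^2\le\frac56\sum c_j^2$. So \eqref{eq:quad} gives
\begin{equation}\label{eq:norm}
\|\varphi\|^2\le\frac{5S}{1296\,\bar\gamma^2}.
\end{equation}
We apply \eqref{eq:H} to the fields $Y_j-q_jX_j+\varphi\hat e_j$ and sum over $j$. Three new terms appear.

First, by \eqref{eq:phi},
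$$\sum_jH(\varphi\hat e_j)=5\int(|\nabla\varphi|^2+4\varphi^2)-3\int f\varphi^2\le80\|\varphi\|^2 .$$
Second, \eqref{eq:stress} gives $\int f\varphi=-\frac5{12}M\sum_jc_j\eta_j$. Therefore
\begin{align*}
2\sum_jH(Y_j,\varphi\hat e_j)&=-6\int f\varphi-40\int\varphi\langle u,\bar u\rangle\\
&\le-\frac{5M}{6\bar\gamma}\sum_{j\in J}(1-y_j)|\eta_j|+40\|\varphi\|\sqrt{m_0m_2}.
\end{align*}
The first term on the right cancels the sum over $J$ in \eqref{eq:sum}. Third, $\varphi x_j$ has components of degrees $1$ and $3$ only. By \eqref{eq:X}, \eqref{eq:triple}, \eqref{eq:quad} and $q_j\le1$,
\begin{align*}
-2\sum_jq_jH(X_j,\varphi\hat e_j)&=2M\sum_jy_j\int\varphi x_j^2-14\int\varphi\sum_jq_jx_ju_3^j\\
&\le\frac M{36}\sum_{j\in J}y_j(1-y_j)+14\|\varphi\|\sqrt{m_3}.
\end{align*}
Writing $\Phi=\|\varphi\|/\sqrt M$, we arrive at
$$0\le-2\hat\eps+5\hat r+\frac1{36}\sum_{j\in J}y_j(1-y_j)+80\Phi^2+14\Phi\sqrt{\hat m_3}+40\Phi\sqrt{m_0\hat m_2}-7m_0 .$$

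By Young's inequality,
$$14\Phi\sqrt{\hat m_3}\le11\hat m_3+\tfrac{49}{11}\Phi^2,\qquad 40\Phi\sqrt{m_0\hat m_2}\le4m_0+100\hat m_2\Phi^2 .$$
Since $\hat m_2\le\hat\eps/7$, the total coefficient of $\Phi^2$ is at most $\frac{929}{11}\bar\gamma$. We have $\frac{929}{11}\cdot\frac5{1296}<0.326$. Moreover $S\le\frac{20}3M$ by \eqref{eq:Xi} and \eqref{eq:apriori}. So \eqref{eq:norm} gives
$$\tfrac{929}{11}\bar\gamma\,\Phi^2\le0.326\,\frac SM=0.326\,S+0.326\,\frac SM\,m_0\le0.326\,S+3m_0 .$$
The terms containing $m_0$ now cancel. Also $0.326(1-y)^2+\frac1{36}y(1-y)\le0.326(1-y)$ for $y\in[0,1]$. Using \eqref{eq:Xi}, we conclude that
$$0\le11\hat m_3+\sum_{l\ge2}\Big(15-2\lambda_l+0.326\cdot\frac{71\lambda_l-25}{30}\Big)\hat m_l .$$
The coefficient of $\hat m_2$ is $-9+0.326\cdot\frac{827}{30}<0$. That of $\hat m_3$ is $-16+0.326\cdot\frac{1466}{30}<0$. For $l\ge4$ it is less than $15-\lambda_l<0$. Hence $\eps=0$.
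\end{proof}

\section{Rigidity of stable tangent maps, when $n=6$}\label{s:six}
\begin{thm}\label{thm:six}
Let $n=6$ and suppose that \eqref{eq:H} holds. If $k\ge200$, or if $k\ge7$ and $u$ takes values in a closed hemisphere, then $\eps=0$.
\end{thm}

We assume these hypotheses throughout the section. Here $\mu=\frac{25}4$, $\tau=\frac94$, $r\le\eps/8$ and $E-6=\eps-6m_0$. Put
$$\eps'=\sum_{j>7}\eps_j\le\eps,\qquad \cS(\phi,\psi)=\int\nabla\phi\cdot\nabla\psi+\Big(\frac{25}4-f\Big)\phi\psi .$$
The harmonic map equation says that $\cS(u^b,\psi)=\frac{25}4(u^b,\psi)$ for all $b$ and $\psi$.

\begin{lem}\label{lem:scalar}
We have $\eps\le0.26$ and $M\ge0.79$. Every smooth function $\phi$ satisfies
\begin{equation}\label{eq:scalar}
\cS(\phi)\ge-\tfrac1{25}\eps'\|\phi\|_\infty^2 .
\end{equation}
\end{lem}
\begin{proof}
Suppose first that $u^b\ge0$ for a unit vector $b$. Then $u^b$ is superharmonic, hence constant, and the constant is zero because $f\not\equiv0$. So $\cS(\phi)=H(\phi b)\ge0$, and $H(Y_b)\ge0$ gives $\eps\le M/4$.

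Suppose next that $k\ge200$, and let $v=(u^8,\dots,u^{k+1})$. Then $\|\nabla v\|^2\le\frac74\eps'$. Testing $-\Delta v=fv$ with $\phi^2v$ gives
$$\int f\phi^2|v|^2\le\int2\phi^2|\nabla v|^2+|v|^2|\nabla\phi|^2 .$$
Hence, by \eqref{eq:phi},
$$0\le\sum_{j>7}H(\phi\hat e_j)\le(k-6)\cS(\phi)+4\int\phi^2|\nabla v|^2 .$$
This implies \eqref{eq:scalar}. Averaging \eqref{eq:dir} over $j>7$ gives $\eps\le\frac M4+\frac{143}{32(k-6)}\eps$.

In both cases $\eps\le0.26M$. Summing \eqref{eq:CS} gives $\frac{36}7(M-r)\le EM$. Since $r\le0.0325M$ and $E\le6.26M$, we get $M\ge0.79$.
\end{proof}

For a unit vector $\theta\in\R^7$ and $t=\langle\theta,x\rangle$, define
$$D_\theta=\int(6-f)t^2,\qquad R_\theta=\|X_\theta\|^2+\tfrac17-|A\theta|^2,\qquad R_j=R_{e_j}.$$
Then \eqref{eq:stress} takes the form
\begin{equation}\label{eq:DR}
|A\theta|^2=1+\tfrac12(E-6)+\tfrac52D_\theta-R_\theta .
\end{equation}

\begin{lem}\label{lem:DR}
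We have $R_\theta\ge0$ and $\sum_jR_j\le\frac{15}8\eps+m_0$. Moreover,
$$D_\theta\le\tfrac12\eps+\tfrac{22}9m_0,\qquad |A\theta|^2\le1+\tfrac74\eps+\tfrac{28}9m_0 .$$
\end{lem}
\begin{proof}
Let $F=tu$ and $W=X_\theta+tu$. The mean of $W$ is $A\theta$, and $\|W\|^2=\|X_\theta\|^2+\frac17$. So $R_\theta$ is the variance of $W$, and in particular $R_\theta\ge\|W_1\|^2$. Also $\sum_jR_j=\eps+7r+m_0$.

The mean of $F$ is $A\theta/7$, and $\|F\|^2=\frac17$. Expanding $F$ in spherical harmonics gives
$$\tfrac{12}7-D_\theta=\|\nabla F\|^2\ge14\big(\tfrac17-\tfrac1{49}|A\theta|^2\big)-8\|F_1\|^2 .$$
With \eqref{eq:DR}, this becomes $D_\theta\le\frac12(E-6)-R_\theta+28\|F_1\|^2$.

By \eqref{eq:triple}, $F_1=t\bar u+(tu_2)_1$ and $W_1=t\bar u+8(tu_2)_1$. Thus $8F_1=W_1+7t\bar u$, and
$$28\|F_1\|^2\le\tfrac7{16}\big(\sqrt{R_\theta}+\sqrt{7m_0}\big)^2\le R_\theta+\tfrac{49}9m_0 .$$
This proves the bound on $D_\theta$. The last bound follows from \eqref{eq:DR}.
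\end{proof}

\begin{lem}\label{lem:mean}
We have $m_0\le0.0105\,\eps+0.003\,\eps'$.
\end{lem}
\begin{proof}
Write $\bar u=\sqrt{m_0}\,b$ with $|b|=1$, and let $a=\max_ja_j$. Put $\psi=1-\langle u,\bar u\rangle$ and $\chi=u^b-\langle Ax,b\rangle$. By the harmonic map equation, $\int ft=0$ and Lemma \ref{lem:DR},
\begin{gather*}
\cS(\psi)=\tfrac{25}4\|\psi\|^2-E\le\tfrac14M-\eps,\qquad \cS(\psi,\chi)=\tfrac{25}4(\psi,\chi)\ge\tfrac{25}4\sqrt{m_0}\,(M-r),\\
\cS(\chi)=\tfrac{25}4\|\chi\|^2+\int(6-f)\langle Ax,b\rangle^2\le\tfrac{25}4(m_0+r)+a^2\big(\tfrac12\eps+\tfrac{22}9m_0\big).
\end{gather*}
Apply \eqref{eq:scalar} to $\phi=25\sqrt{m_0}\,\psi-\chi$, for which $\|\phi\|_\infty^2\le5000m_0+2(1+a)^2$. The terms in $m_0\eps$ have total coefficient at most $-625+40+200<0$. Dropping them, we obtain
$$\Big(\frac{625}4M-\frac{25}4-\frac{22}9a^2\Big)m_0\le\Big(\frac{25}{32}+\frac{a^2}2\Big)\eps+\frac2{25}(1+a)^2\eps' .$$
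Lemmas \ref{lem:scalar} and \ref{lem:DR} give $M\ge0.79$ and $a^2\le2.11$. Hence $112m_0\le2.32\eps$, and $m_0\le0.0054$. This improves the two bounds to $M\ge0.994$ and $a^2\le1.472$. Inserting them gives $145m_0\le1.52\eps+0.4\eps'$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:delta}
Let $\delta_j=(1-a_j)_+$ for $1\le j\le7$. Then $\sum_j\delta_j\le3.86\,\eps$.
\end{lem}
\begin{proof}
We first bound $a_j$ from below. Let $t=x_j$ and $\phi=(1+\frac53t^2)^{1/2}$. On $\Sp^6$, the integrals of $t^2(1-t^2)$, $t^4(1-t^2)$ and $t^6(1-t^2)$ are $\frac2{21}$, $\frac2{77}$ and $\frac{10}{1001}$. By the Cauchy--Schwarz inequality, $\int t^4(1-t^2)\phi^{-2}\ge\frac2{77}\cdot\frac{39}{64}$. Therefore
$$\int|\nabla\phi|^2=\frac{25}9\Big(\frac2{21}-\frac53\int\frac{t^4(1-t^2)}{\phi^2}\Big)<0.1913,\qquad \int|\nabla\phi|^2+\frac14\phi^2<0.501 .$$
So $\cS(\phi)\le0.501-(E-6)+\frac53D_{e_j}$. By \eqref{eq:scalar}, \eqref{eq:DR} and the preceding lemmas,
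$$\tfrac23(1-a_j^2)\le0.501-\tfrac1{12}\eps+\tfrac{26}3m_0+\tfrac8{75}\eps'\le0.503+0.133\,\eps' .$$
Thus $a_j^2\ge0.245-0.2\eps'$. As $\eps'\le0.26$, this implies $(55a_j+1)/14\ge2-\eps'$.

Now take $q=1$ in \eqref{eq:dir} and substitute $\Gamma_j=a_j^2-\frac17+R_j$. By \eqref{eq:H},
$$(1-a_j)\,\frac{55a_j+1}{14}\le\frac{143}{32}\eps_j-\eps+\frac94R_j .$$
If no $\delta_j$ is positive, there is nothing to prove. Otherwise we sum over the indices with $\delta_j>0$ and get
$$(2-\eps')\sum_j\delta_j\le\frac{143}{32}(\eps-\eps')-\eps+\frac94\Big(\frac{15}8\eps+m_0\Big)\le7.72\,\eps-4\eps' .$$
The right side is at most $3.86\,\eps\,(2-\eps')$.
\end{proof}

We now come to the main test function. Define $B:\R^7\to\R^{k+1}$ by $Be_j=e_j/\max\{1,a_j\}$, and set
$$z=1-\langle u,Bx\rangle\in[0,2],\qquad \bar z=\int z=\frac17\sum_j\delta_j .$$

\begin{lem}\label{lem:z}
For every constant $\alpha$,
$$\cS(\alpha+z)\le\tfrac14(\alpha+\bar z)^2-(1+\alpha)^2(E-6)+0.6(\eps-\eps')+2.3\,m_0+0.431\Big(\sum_j\delta_j\Big)^2 .$$
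\end{lem}
\begin{proof}
Let $\xi=B^Tu$, $c=\langle\xi,x\rangle=1-z$ and $h=\xi-x$. Write $\dv\xi=\sum_i\nabla x_i\cdot\nabla\xi^i$. The tangential part $\xi^\top$ of $\xi$ has divergence $\dv\xi-6c$. Testing $-\Delta\xi=f\xi$ with $x$ and with $cx$ gives
$$\int fc=6\int c,\qquad \int fc^2=\int c\dv\xi+\nabla c\cdot(\nabla c-\xi^\top).$$
Hence $\int|\nabla c|^2-fc^2=\int6c^2-2c\dv\xi$. We have $\dv\xi=6+\dv h$ and $\int\dv h=-6\bar z$. A substitution now gives
\begin{equation}\label{eq:zid}
\cS(\alpha+z)=\tfrac14\alpha^2+\tfrac12\alpha\bar z-(1+\alpha)^2(E-6)+\int\Big(\frac{49}4z^2+2z\dv h\Big).
\end{equation}

Expand $h$ in vector spherical harmonics:
$$h=h^\perp+\sum_{j\ge1}\Big(P_jx+\frac{\nabla P_j}j\Big)+\sum_{j\ge0}\Big(P_j'x-\frac{\nabla P_j'}{j+5}\Big).$$
Here $P_j$ and $P_j'$ are scalar spherical harmonics of degree $j$, and $h^\perp$ is tangential and divergence free. All summands are mutually orthogonal. The components of the two $j$-th summands have degrees $j-1$ and $j+1$, and their squared norms are $\frac{2j+5}j\|P_j\|^2$ and $\frac{2j+5}{j+5}\|P_j'\|^2$. The part of $h$ of degree at least two is $B^Tw$, and $\|B\|\le1$. Consequently
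\begin{equation}\label{eq:bessel}
\sum_{j\ge3}(\lambda_{j-1}-6)\frac{2j+5}j\|P_j\|^2+\sum_{j\ge1}(\lambda_{j+1}-6)\frac{2j+5}{j+5}\|P_j'\|^2\le\eps-\eps' .
\end{equation}
In low degrees, $P_0'=-\bar z$, $P_1=\langle B^T\bar u,x\rangle$ and $P_2=-\sum_i\delta_i(x_i^2-\frac17)$. By \eqref{eq:quad},
$$\|P_1\|^2\le\frac{m_0}7,\qquad\|P_2\|^2\le\frac4{147}\Big(\sum_i\delta_i\Big)^2 .$$

The components of degree $j$ of $z$ and $\dv h$ are $-P_j-P_j'$ and $-(j-1)P_j+(j+6)P_j'$. So degree $0$ contributes $\frac14\bar z^2$ to the integral in \eqref{eq:zid}, and degree $j\ge1$ contributes
$$\big(2j+\tfrac{41}4\big)\|P_j\|^2+\tfrac{21}2(P_j,P_j')-\big(2j-\tfrac14\big)\|P_j'\|^2\le\kappa_j\|P_j\|^2+\kappa_j'\|P_j'\|^2,$$
where
$$\kappa_j'=\frac35(\lambda_{j+1}-6)\frac{2j+5}{j+5},\qquad \kappa_j=2j+\frac{41}4+\frac{441}{16(2j-\frac14+\kappa_j')} .$$
One finds $\kappa_1=16$ and $\kappa_2<15.82$. For $j\ge3$,
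$$\kappa_j\le2j+11.2\le\frac35(\lambda_{j-1}-6)\frac{2j+5}j .$$
The lemma follows from \eqref{eq:zid} and \eqref{eq:bessel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
Take $\alpha=5.5\eps\le1.43$. Lemmas \ref{lem:mean} and \ref{lem:delta} give
$$E-6\ge0.937\eps-0.018\eps',\qquad \bar z\le0.552\eps .$$
We apply \eqref{eq:scalar} to $\alpha+z$ and use Lemma \ref{lem:z}. The total coefficient of $\eps'$ is at most
$$0.018\cdot2.43^2-0.6+2.3\cdot0.003+\tfrac1{25}\cdot3.43^2<0 .$$
The remaining terms give
\begin{align*}
0&\le\tfrac14(6.052\,\eps)^2-0.937\,\eps(1+5.5\eps)^2+0.625\,\eps+0.431(3.86\,\eps)^2\\
&\le-\eps\,(0.31-5.3\,\eps+28\,\eps^2).
\end{align*}
The last quadratic is positive, since $5.3^2<4\cdot0.31\cdot28$. Hence $\eps=0$.
\end{proof}

Theorem \ref{thm:2} follows from Theorems \ref{thm:low} and \ref{thm:six} and Lemma \ref{lem:zero}.

\section{Structure of the singular set}\label{s:sing}
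\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $p=d-n-1$. If $p<0$, then $u$ is smooth by \eqref{eq:Li}, so assume $p\ge0$.

Let $U$ be a non-constant $0$-homogeneous stable stationary map on $\R^d$ that is invariant along a $p$-plane and satisfies (a), (b) or (c). It descends to a stable stationary map on $\R^{n+1}$. The singular set of the latter is a cone of dimension zero by \eqref{eq:Li}, so this map is regular. By Theorem \ref{thm:2}, $U$ is a model map.

By compactness and $\eps$-regularity, the tangent maps of $u$ at singular points are non-constant, stable and stationary. They also inherit (c). The singular points at which no tangent map is invariant along a $p$-plane form a set of dimension at most $p-1$, by the usual stratification \cite[Chapter 3]{Simon}. This proves (1). If $p=0$, the previous paragraph applies to every tangent map at a singular point. The blow-ups converge smoothly on annuli, so (2) follows.

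We turn to (3), and may assume $p\ge1$. Let $\Theta(x,\rho)=\rho^{2-d}\int_{B_\rho(x)}|\nabla u|^2$. This is monotone in $\rho$, with limit $\Theta(x)$ as $\rho\to0$. Let $\Theta_0$ be the density of a model map at the origin. The set $F=\{\Theta\ge\Theta_0\}$ is closed, and $\Sigma\subset F\subset\sing u$. Fix $x_0\in\Sigma$ and a small $\delta>0$. All balls below lie near $x_0$, where the ratios $\Theta(x,\rho)$ are bounded.

Call $(x,\rho)$ \emph{good} if $u(x+\rho\,\cdot)$ is within $\eta$ in $L^2(B_4)$ of a model map. Denote the singular $p$-plane of that model map by $V$. If $\eta$ is small, the rescaled map is smooth and uniformly close to the model map on the part of $B_3$ at distance at least $\delta/2$ from $V$. It therefore has degree $\pm1$ on the boundary of every normal $(k+1)$-disc of radius $\delta$ centered in $V\cap B_2$. Each such disc contains a singular point. By (1), almost every such disc contains a point of the rescaled set $\Sigma$. So at a good pair,
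\begin{equation}\label{eq:flat}
\sing u\cap B_{2\rho}(x)\subset B_{\delta\rho}(x+V),\qquad (x+V)\cap B_{2\rho}(x)\subset B_{2\delta\rho}(F).
\end{equation}

Given $\eta'>0$, we can choose $\rho_0$ so that, for all $x\in F$ close to $x_0$, the pair $(x,\rho_0)$ is good and
$$\Theta_0\le\Theta(x,\rho)\le\Theta_0+\eta'\qquad\text{for }\rho\le8\rho_0 .$$
We claim that, if $\eta'$ is small, goodness of such a pair $(x,\rho)$ implies goodness of $(x,\rho')$ for all $\rho'\in[\rho/2,\rho]$. Otherwise, let $\eta'\to0$ along a sequence of counterexamples. The rescaled maps subconverge strongly to a map $U$ whose density ratio at the origin is constantly $\Theta_0$. Thus $U$ is $0$-homogeneous. By \eqref{eq:flat} and upper semicontinuity, $U$ has density at least $\Theta_0$ at $p$ linearly independent points. It is then invariant along their span \cite[Section 3.3]{Simon}, so it is a model map. This is a contradiction.

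Hence \eqref{eq:flat} holds for all $x\in F$ near $x_0$ and all $\rho\le\rho_0$. The same limiting argument shows that the tangent maps at these points are model maps. Suppose that a singular point $y$ near $x_0$ is not in $F$. Let $x\in F$ be a nearest point and $\rho=|x-y|$. Then \eqref{eq:flat} gives $\operatorname{dist}(y,F)\le3\delta\rho<\rho$, which is impossible.

Thus $\sing u=F=\Sigma$ near $x_0$, and by \eqref{eq:flat} this set is Reifenberg flat with a constant tending to zero with $\delta$. Reifenberg's topological disc theorem \cite{Rei} shows that it is locally a bi-H\"older image of a $p$-disc, with exponent tending to $1$ as $\delta\to0$.
\end{proof}

\section{Index estimates}\label{s:index}
The index of $u:\Sp^n\to\Sp^k$ is the largest dimension of a space on which $I$ is negative definite. No stability is assumed in this section.

\begin{proof}[Proof of Theorem \ref{thm:3}]
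For a totally geodesic isometric embedding, the Jacobi operator splits into two parts. The tangential part is that of the identity map of $\Sp^n$, which has index $n+1$ \cite{Sm}. The normal part consists of $k-n$ copies of $-\Delta-n$, each of index one. So the index is $k+1$.

For any other non-constant harmonic map, $\eps>0$ by Lemma \ref{lem:zero}. Let $I'=I+(n-2)(\cdot,\cdot)$, and let $b_1,\dots,b_{n+1}$ be orthonormal vectors in $\R^{k+1}$. The quantity $3T_b-(n-2)C_b$ is nonnegative, and its sum over an orthonormal basis of $\R^{k+1}$ is $3E-(n-2)M$. Hence \eqref{eq:Y} gives
$$\sum_{i=1}^{n+1}I'(Y_{b_i})\le3E-(n-2)M-(n+1)\big(E-(n-2)M\big)=-(n-2)\eps<0 .$$
So the quadratic form $b\mapsto I'(Y_b)$ has at most $n$ nonnegative eigenvalues. It follows that $I'$ is negative definite on a space of fields of dimension $k+1-n$.

By \eqref{eq:X}, the fields $X_\theta$ span an $(n+1)$-dimensional subspace of the kernel of $I'$. The sum of the two spaces is direct and has dimension $k+2$. On it we have $I\le-(n-2)\|\cdot\|^2$. The index is therefore at least $k+2$.
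\end{proof}

\end{document}
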